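\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\vol}{\op{vol}}
\newcommand{\inv}{\op{inv}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\title{Endoscopic transfer of motivic orbital integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove endoscopic transfer for reductive Lie algebras over $k(\!(t)\!)$
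as an identity of virtual motives. Every motivic test function has a
matching function on each endoscopic Lie algebra. The group may be
ramified and need not be quasi-split. We also prove that the motivic
Fourier transform preserves matching. This solves the problem, posed by
Gordon and Hales, of making Waldspurger's theorem motivic.
\end{abstract}

\maketitle

An orbital integral over a local field counts points on varieties over
the residue field, and an endoscopic identity says that two such counts
agree. Hales found that some of these identities are explained by
isogenies of elliptic curves \cite{Ha1}, and proposed that they should
come from identities of motives \cite{Ha2}. Short of the Tate
conjecture, an equality of point counts does not produce the algebraic
cycles that this requires. This article proves endoscopic transfer on
Lie algebras at the level of virtual motives, for all test functions,
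all reductive groups, and all endoscopic groups.

Gordon and Hales proved that Shalika germs and transfer factors are
constructible, and used this to move the numerical identities to large
positive characteristic. They asked for a motivic version of
Waldspurger's theorem \cite{Wa} that the fundamental lemma implies
transfer \cite[\S7.3]{GH}. There are two close earlier results.
Hrushovski and Kazhdan showed that the motivic Fourier transform
preserves matching between two division algebras of prime degree
\cite{HK}. Forey, Loeser and Wyss proved the motivic fundamental lemma
\cite{FLW}, which is the transfer of one function on an unramified
group. Their theorem is an input to ours.

The comparison of two trace formulas on Lie algebras is Waldspurger's
idea, and we keep it. His proof also uses the duality between functions
and distributions and the density of regular orbital integrals. These
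are not available when the coefficients are motives. We give an argument
that uses only Fubini's theorem, Poisson summation, and division by
volumes. At an auxiliary place we use rapidly oscillating Gaussians,
whose Fourier transforms are given by Weil's formula. Density is
replaced by a B\'ezout identity between two polynomials in a dilation.
This last step is a constructive form of a known homogeneity argument,
which appears in Aizenbud's uncertainty principle \cite{Ai}. Related
uses of the Fourier transform occur in work of Zhang \cite{Zh} and
Beuzart-Plessis \cite{BP} on the Jacquet--Rallis comparison.

Our results have two limitations. They concern Lie algebras rather than
groups. They hold in rings of virtual motives in which volumes have been
made invertible, such as the completion by weight, and we do not obtain
them in the Grothendieck ring itself.

\section{Statement of results}

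Throughout, $k$ is a pseudo-finite field of characteristic zero that
contains $\bar{\mathbb Q}$ and is $\aleph_1$-saturated. Every field of
characteristic zero embeds in such a field. We put $\cO=k[[t]]$ and
$F=k(\!(t)\!)$. We write $\Lambda$ for $\bar{\mathbb Q}$ when it is used
as a field of coefficients.

A {\it summation theory} is a way of summing functions over the
definable sets of $k$, with values in a ring $R$, that obeys the rules
for sums over a finite field. It is {\it motivic} if the number of
points of a variety factors through the Grothendieck ring of Chow
motives. The axioms are in Section~\ref{sec:axioms}. Our first theorem,
proved in Section~\ref{sec:construction}, shows that they can be met
without collapsing motives to numbers.

\begin{theorem}[motivic summation]\label{thm:ring}
There is a motivic summation theory whose ring of values contains, for
every algebraically closed subfield $k_1\subset k$, the weight
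completion of the Grothendieck ring of Chow motives over $k_1$.
\end{theorem}

Now fix any motivic summation theory. It gives $R$-valued test functions
and integrals on smooth $F$-varieties (Section~\ref{sec:test}). Let $G$
be a quasi-split reductive group over $F$, and let $H$ be an endoscopic
group. We write $\chi:\fg\to\fc$ and $\chi_H:\fh\to\fc_H$ for the
Chevalley quotients, and $\nu:\fc_H\to\fc$ for the natural map. The
regular semisimple fibers of $\chi$ and $\chi_H$ carry Leray measures,
which absorb the usual discriminant factors. Our main result is the
following. It is proved in Sections~\ref{sec:bezout} and
\ref{sec:inner}.

\begin{theorem}[motivic endoscopic matching]\label{thm:match}
Let $G'$ be any inner form of $G$, and let $\Delta$ be the transfer
factor for $(G',H)$. For every test function $f$ on $\fg'(F)$ there is a
test function $f^H$ on $\fh(F)$ such that
\[
\int_{\chi_H(Y)=a_H} f^H(Y)
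=\int_{\chi(X)=\nu(a_H)}\Delta(a_H,X)\,f(X)
\]
in $R$, for all $G$-regular $a_H\in\fc_H(F)$.
\end{theorem}

The proof rests on the next theorem, which is proved in
Section~\ref{sec:fourier}. Here $\cF$ is the Fourier transform for the
self-dual measure, multiplied by the Weil index.

\begin{theorem}[Fourier transform]\label{thm:fourier}
Let $f$ be a family of test functions on the pure inner forms of $\fg$.
If $f$ matches $f^H$, then $\cF f$ matches $\cF f^H$.
\end{theorem}

We also obtain a motivic form of the matching of Shalika germs that
underlies \cite{GH}. The proof appears in Section~\ref{sec:bezout}.

\begin{cor}[motivic Shalika germs]\label{cor:germs}
There are finitely many test functions $\phi_i$, one for each rational
nilpotent orbit in a pure inner form of $\fg$, such that near $0$ the
orbital integrals of any test function are those of an $R$-linear
combination of the $\phi_i$. If $\phi^H_j$ are the corresponding
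functions on $\fh$, there are $m_{ij}\in R$ such that
\[
O^\kappa(a_H,\phi_i)=\sum_j m_{ij}\,SO(a_H,\phi^H_j)
\]
for all $G$-regular $a_H$ near $0$.
\end{cor}

The proofs of the last three results apply to every summation theory in
which the fundamental lemma holds.

\section{Summation over a pseudo-finite field}

\subsection{Axioms}\label{sec:axioms}

Definable sets are subsets of $k^n$, defined in the language of rings
with parameters. A summation theory consists of a commutative
$\Lambda$-algebra $R$ and, for each definable set $S$, an $R$-algebra
$\cC(S)$ of functions $S\to R$ with an $R$-linear form $\sum_S$. We write
$\#S=\sum_S1$ and require the following.
\begin{enumerate}
\item[(S1)] The algebras $\cC(S)$ are stable under extension by zero and
under pullback by definable maps.
\item[(S2)] A sum over a finite set is the ordinary sum. If $\pi:S\to S'$
is definable and $\phi\in\cC(S)$, then summing over fibers gives
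$\pi_!\phi\in\cC(S')$, and $\sum_{S'}\pi_!\phi=\sum_S\phi$.
\item[(S3)] If $\pi$ is onto, then $\pi_!1$ is a unit of $\cC(S')$.
\item[(S4)] There is a homomorphism $\psi:k\to R^\times$ in $\cC(k)$ with
$\sum_k\psi=0$.
\end{enumerate}
Elements of $\cC(S)$ are actual functions. Thus two sums agree as soon
as their terms agree at each $k$-point. A Cavalieri principle of this
kind is suggested in \cite{HK}. By (S3), the element $\LL=\#k$ and all
$\LL^i-1$, for $i\ge1$, are units.

Let $\phi$ be an isomorphism-invariant function on a definable groupoid.
We define its sum to be $\sum_x\phi(x)/n(x)$, where $x$ runs over objects
and $n(x)$ is the count of all arrows with source $x$. The usual double
counting, which needs only (S2) and (S3), shows that this sum is
invariant under definable equivalences and can be computed along the
fibers of a definable functor. This covers quotients by definable
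equivalence relations. It also covers the $k$-points of a stack of
finite type with affine stabilizers, since such a stack is stratified by
quotients $[X/GL_n]$.

\subsection{Construction}\label{sec:construction}

For a variety $S$ over a field of characteristic zero, let $\bK(S)$ be
the Grothendieck ring of constructible \'etale motives on $S$ with
coefficients in $\Lambda$ \cite{Ay}, tensored with $\Lambda$. A morphism
$p:X\to S$ has the class $[X]=[p_!\mathbf 1]$. Over a field, $\bK$ is the
Grothendieck ring of Chow motives, tensored with $\Lambda$ \cite{Bo}. A
summation theory is {\it motivic} if there is a $\Lambda$-algebra
homomorphism $\bK(k)\to R$ that sends $[X]$ to $\#X(k)$ for every
variety $X$.

Let $W_w\subset\bK(S)$ be spanned by the motives whose $\ell$-adic
cohomology sheaves all have punctual weights at most $w$. The condition
is imposed on motives, not on their classes. A difference $[M]-[M']$ is
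not declared small merely because $M$ and $M'$ have the same
realization. The weight completion is $\varprojlim\bK/W_w$, as
$w\to-\infty$. We use the following standard facts \cite{Ay,De}, writing
$\LL=[\mathbb A^1]$.
\begin{enumerate}
\item[(a)] The filtration is exhaustive, multiplicative, and stable under
pullback. If $p$ has fibers of dimension at most $d$, then
$p_!W_w\subset W_{w+2d}$.
\item[(b)] If $X\to S$ is smooth with geometrically irreducible fibers
of dimension $d$, then $[X]\in\LL^d(1+W_{-1})$. This follows by taking
the cone of the trace map.
\item[(c)] Motives over a field, relations among their classes, and
bounds on their weights descend to a finitely generated subfield, and
spread out over a variety with that function field.
\end{enumerate}
A geometric series gives a cancellation rule. For any ideal $J$ and any
$u\in\Lambda^\times\LL^d(1+W_{-1})$,
\begin{equation}\label{eqn:cancel}
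xu\in J+W_{w+2d}\quad\Longrightarrow\quad x\in J+W_w.
\end{equation}
Let $k_{(n)}$ be the extension of $k$ of degree $n$. Let $I\subset\bK(k)$
be the ideal generated by the classes $[\op{Spec}k_{(n)}]$, for $n>1$.

\begin{lem}\label{lem:fubini}
Let $p:S\to\op{Spec}k$ be a variety of dimension $d$, and let
$x\in\bK(S)$. If $s^*x\in I+W_w$ for every $s\in S(k)$, then
$p_!x\in I+W_{w+2d}$.
\end{lem}

\begin{proof}
By induction on $d$, it is enough to take $S$ integral and to show that
$x\in I\bK(U)+W_w$ on a dense open set $U$. If $S$ is not geometrically
irreducible, some $U$ maps to $\op{Spec}k_{(n)}$ with $n>1$, and there
$nx=[\op{Spec}k_{(n)}]x$. So assume that $S$ is geometrically
irreducible. Choose a countable subfield $k_0$ over which $S$, $x$, and
all the $k_{(n)}$ are defined.

Let $s\in S(k)$ be generic over $k_0$. By (c), the relation at $s$
spreads over a $k_0$-variety $S'$ with $k_0(S)\subset k_0(S')\subset k$.
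After shrinking, we may factor $S'\to S''\to U$, where the first map is
as in (b) and the second is finite \'etale. The point $s$ lifts to
$S''(k)$. Push the relation to $S''$, cancel $[S']$ by
\eqref{eqn:cancel}, and push to $U$. This gives
$x[S'']\in I\bK(U)+W_w$.

Only countably many $S''$ occur. The images of the sets $S''(k)$, together
with the proper closed $k_0$-subvarieties, cover $S(k)$. By saturation,
finitely many suffice. We obtain a dense open set $U$ and a finite
\'etale $Y\to U$, onto on $k$-points, with $x[Y]\in I\bK(U)+W_w$.

Let $\Sigma$ be the group of a connected Galois cover of $U$ that splits
$Y$. Let $\bar\Sigma$ be its cyclic quotient acting on the constants.
Artin motives give a ring homomorphism from class functions on $\Sigma$
to $W_0\subset\bK(U)$. Let $e$ be the indicator function of the elements
that map to generators of $\bar\Sigma$. By the Chebotarev theorem for
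pseudo-finite fields \cite{FJ}, each such element generates the
decomposition group of a $k$-point of $U$. So the permutation character
of $Y$ does not vanish on these elements, and $[Y]$ divides $e$. Hence
$xe\in I\bK(U)+W_w$. Finally, $1-e$ is a linear combination of the
permutation characters of the nontrivial quotients of $\bar\Sigma$, so it
lies in $I\bK(U)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
Put $R_1=\varprojlim\bK(k)/(I+W_w)$. For a variety $S$, let $\cC_1(S(k))$
consist of the uniform limits of the functions $s\mapsto s^*x$, for
$x\in\bK(S)$. By Lemma~\ref{lem:fubini}, the class $p_!x\in R_1$ depends
only on this function, and does so continuously. This defines sums.
Base change gives (S2) for morphisms of varieties.

By Galois stratification and Artin induction, the indicator function of
a definable set is a rational combination of functions
$s\mapsto\op{card}Y_s(k)$, with $Y$ quasi-finite over the Zariski closure
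of the set \cite{DL,FJ}. Since $[Y_s]\equiv\op{card}Y_s(k)$ modulo $I$,
indicator functions belong to $\cC_1$. Using graphs, we get (S1) and
(S2) for all definable maps.

Let $Y$ be a variety of dimension at most $d$. By (b), we have
$[Y]\equiv n\LL^d$ modulo $I+W_{2d-1}$, where $n$ counts the
$k$-components of dimension $d$ that are geometrically irreducible.
Therefore a nonempty definable set has count in $c\LL^d(1+W_{-1})$, where
$d$ and $c>0$ are its dimension and measure in the sense of \cite{CDM}.
In a definable family the pair $(d,c)$ takes finitely many values, each
on a definable set \cite{CDM}. A geometric series now gives (S3).

To obtain (S4), let $\cC(S)$ consist of the $\phi\in\cC_1(S\times k)$
whose sums over the last variable vanish, with convolution in that
variable as product. Let $R=\cC(\text{point})$ and
$\psi(c)=\delta_c-\LL^{-1}$. Then (S1)--(S4) hold, and $r\mapsto r\psi(0)$
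embeds $R_1$ in $R$.

Finally, suppose that $x\in\bK(k_1)$ lies in $I+W_w$ over $k$. Spread the
relation over a smooth integral $k_1$-variety $p:S\to\op{Spec}k_1$ of
dimension $d$. The generators of $I$ that occur become nontrivial
quotients of one connected cyclic cover of $S$. They are killed by the
indicator function $e$ of the generators of its group, so $xe\in W_w$.
By Artin induction and (b), we have $p_!e\in c\LL^d(1+W_{-1})$, where
$c>0$ is the proportion of generators. Now \eqref{eqn:cancel} gives
$x\in W_w$ over $k_1$. So the completion of $\bK(k_1)$ embeds in $R_1$.
\end{proof}

The map $\phi\mapsto\phi(0)-\phi(1)$ is an $R_1$-linear retraction
$R\to R_1$ that commutes with sums. So if the function $f$ in
Theorem~\ref{thm:match} involves no exponentials, then $f^H$ can be
chosen to involve none.

\section{Motivic orbital integrals}

\subsection{Test functions}\label{sec:test}

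Let $X$ be a smooth closed subvariety of $\mathbb A^n_F$. The quotient
$(t^{-N}\cO/t^N\cO)^n$ is a finite dimensional $k$-vector space. A {\it
cylinder} in $X(F)$ is the preimage of a definable subset of such a
space. In particular, it is bounded. A {\it test function} is the
pullback of an element of $\cC((t^{-N}\cO/t^N\cO)^n)$, extended by zero.
These notions do not depend on the embedding. On a general smooth
variety we take finite unions and finite sums over affine open sets. A
function is {\it carried} by a set if it vanishes off that set.

Put $|x|=\LL^{-\op{ord}x}$. The integral of a test function against a
volume form $\omega$ is defined in the usual way. One chooses an
$\cO$-model whose integral points carry $f$, sums $f|\omega|$ over their
image modulo $t^M$ for large $M$, and multiplies by $\LL^{-M\dim X}$.

\begin{lem}\label{lem:int}
Let $\pi:X\to Y$ be a smooth morphism of smooth $F$-varieties, equipped
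with volume forms where integrals occur.
\begin{enumerate}
\item Every countable cover of a cylinder by cylinders has a finite
subcover.
\item The image of a cylinder under $\pi$ is a cylinder. Integration
along fibers sends a test function $f$ to a test function $\pi_!f$, and
$\int_Y\pi_!f=\int_Xf$.
\item The volume of a nonempty cylinder is a unit. A test function
carried by a cylinder inside $\pi(X(F))$ has the form $\pi_!f$.
\item If a test function on $X$ vanishes on $Z(F)$, for a closed
subvariety $Z$, then it is carried by a cylinder of $X\setminus Z$.
\end{enumerate}
\end{lem}

\begin{proof}
A bounded point is a countable tuple of elements of $k$, subject to
countably many equations. So (1) follows from saturation. Part (2),
including independence of the model, is the standard calculus of
cylinders \cite{CNS}. Its proof uses Hensel's lemma to show that certain
truncation maps have affine spaces as fibers, and then applies (S2).

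The volume of a nonempty cylinder $B$ is a power of $\LL$ times the count
of a nonempty definable set. The same holds for the values of $\pi_!1_B$
on $\pi(B)$. By (S3), this function is invertible there. Given a test
function $h$ as in (3), parts (1) and (2) give a cylinder $B$ such that
$\pi(B)$ carries $h$. Take $f=1_B\cdot\pi^*(h/\pi_!1_B)$.

For (4), the residue classes that meet $Z(F)$ form a definable set, by
Greenberg's theorem \cite{Gr}. The remaining classes carry the function.
They form a cylinder of $X\setminus Z$ by (1).
\end{proof}

Suppose that $Y(F)$ is partitioned by the images of finitely many smooth
morphisms. By (1) and (2), each part meets every cylinder in a cylinder.
This applies to the rational orbits in a homogeneous space. It also
applies to the loci on which a torsor has a given isomorphism class.

\subsection{Endoscopic data}

Fix a topological generator of $\op{Gal}(\bar k/k)$. The group
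$\Gamma=\op{Gal}(\bar F/F)$ is topologically finitely generated, so
$H^1(F,\cdot)$ is finite for every linear algebraic group
\cite[III.4]{Se}. Lang's theorem holds over $k$. Let $\mathcal I$ be the
inertia group. For a connected reductive group $M$, Steinberg's theorem
and the Kottwitz homomorphism \cite[\S7]{Ko2} give a functorial map
\begin{equation}\label{eqn:kottwitz}
H^1(F,M)\to H^1(k,\pi_1(M)_{\mathcal I})=(\pi_1(M)_\Gamma)_{\rm tors}.
\end{equation}
It is bijective for tori. So each $\kappa\in Z(\hat M)^\Gamma$ defines a
function $\langle\cdot,\kappa\rangle$ on $H^1(F,M)$. Dual groups are taken
over $\Lambda$.

We use endoscopic data in the form of \cite[\S1]{Ng2}. Let $X_*$ be the
cocharacter lattice of the pinned split form of $G$, with Cartan
subalgebra $\ft$ and Weyl group $W$. The group $G$ is given by a
homomorphism $\rho_G$ from $\Gamma$ onto a finite group $\Theta$ of pinned
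automorphisms. Let $\kappa:X_*\to\Lambda^\times$ have finite order. The
roots of $H$ are the $\alpha$ with $\kappa(\alpha^\vee)=1$, and $W_H$ is
their Weyl group. The quasi-split form $H$ is given by a lift
\[
\rho:\Gamma\to(W\rtimes\Theta)_\kappa/W_H
\]
of $\rho_G$. The spaces $\fc$ and $\fc_H$ are the twists of $\ft/W$ and
$\ft/W_H$. They are affine spaces with homogeneous coordinates.

For regular semisimple $a\in\fc(F)$, let $T_a$ be the centralizer of the
Kostant section at $a$. A lift of $a$ to $\ft(\bar F)$ defines
$\rho_a:\Gamma\to W\rtimes\Theta$, which gives the Galois action on
$X_*(T_a)$. A point $a_H$ is {\it $G$-regular} if $a=\nu(a_H)$ is regular
semisimple. In that case $T_a$ is also the torus attached to $a_H$, and
$\kappa$ defines an element of $\hat T_a^\Gamma$.

\subsection{Matching}\label{sec:matching}

For each class in $H^1(F,G)$ choose a torsor $\eta$, with pure inner forms
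$G_\eta$ and $\fg_\eta$. A {\it test family} $f$ consists of a test
function $f_\eta$ on each $\fg_\eta(F)$. The rational orbits over $a$, in
all the $\fg_\eta$ together, are classified by their invariant
$\inv\in H^1(F,T_a)$ relative to the Kostant section.

Fix volume forms $dX$ on $\fg$ and $da$ on $\fc$. The first induces forms
on every $\fg_\eta$ and $G_\eta$. Let $O_\xi(a,f)$ be the integral of $f$,
against the Leray form $dX/da$, over the orbit with invariant $\xi$. For
$\kappa'\in\hat T_a^\Gamma$ put
\[
O^{\kappa'}(a,f)=\sum_{\xi\in H^1(F,T_a)}\langle\xi,\kappa'\rangle\,O_\xi(a,f).
\]
We write $O^\kappa(a_H,f)$ when $a$ and $\kappa'$ come from $a_H$. We write
$SO$ for the same construction on $\fh$ with $\kappa'=1$. These functions
are locally constant on the $G$-regular set, because
$G_\eta/T\times\op{Lie}T\to\fg_\eta$ is finite \'etale over the regular
semisimple set. A test function $f^H$ on $\fh(F)$, extended by zero to the
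other pure forms, {\it matches} $f$ if
\[
SO(a_H,f^H)=O^\kappa(a_H,f)\quad\text{for all $G$-regular }a_H.
\]
So the transfer factor is $\langle\inv X,\kappa\rangle$. Over a $p$-adic
field this is the factor of Langlands and Shelstad \cite{LS} without its
discriminant term, up to inverting $\kappa$ \cite{Ko3}.

The Leray form equals $dg/dt^G$ for an invariant form $dt^G$ on $T_a$. Up
to a constant, $dt^G$ is the standard form on the split torus divided by
the product of the positive roots. Hence $dt^H/dt^G$ is a constant times
the Jacobian of $\nu$.

\subsection{The unit element}

Suppose that $G$ is unramified and that the volume forms are generators
over $\cO$. Let $e_G=1_{\fg(\cO)}/\vol G(\cO)$, extended by zero to the
other pure forms.

\begin{theorem}[Forey--Loeser--Wyss]\label{thm:fl}
If $G$ and $\rho$ are unramified, then $e_G$ matches $e_H$ in every
motivic summation theory.
\end{theorem}

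This is the motivic fundamental lemma of \cite{FLW}, in our notation.
They prove Ng\^o's identity $O^\kappa_a=q^rSO_{a_H}$ for virtual motives,
with $\LL$ in place of $q$. In that identity $G(\cO)$ and $H(\cO)$ have
volume one, both sides use the same measure on $T_a$, and $r$ is the
valuation of the Jacobian of $\nu$. The factor $\LL^r$ is the change from
$dt^G$ to $dt^H$. Their virtual motive of a definable set is that of
\cite{DL}. It is computed by Artin induction, so it maps to the count of
the set under $\bK(k)\to R$. The passage from affine Springer fibers to
orbital integrals \cite[\S8.2]{Ng2} is an instance of (S2), and classes of
connected groups may be cancelled by (S3).

We also need the following form of \cite[Prop.~7.5]{Ko1}.

\begin{lem}\label{lem:vanish}
Let $G$ be unramified and let $\kappa\in\hat T_a^\Gamma$. If
$\rho_a(\mathcal I)\not\subset W_H$, then $O^\kappa(a,e_G)=0$.
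\end{lem}

\begin{proof}
Embed $G$ in an unramified group $G_1$ with the same derived group and
with connected center. Put $D=G_1/G$, and let $T_1\subset G_1$ be the
maximal torus containing $T=T_a$. Let $N$ be the finite kernel of
$X_*(T)_{\mathcal I}\to X_*(T_1)_{\mathcal I}$. If $\kappa$ were trivial on
$N$, it would extend to an $\mathcal I$-invariant point of $\hat T_1$. The
stabilizer in $W$ of such a point is $W_H$, because $\hat G_1$ has simply
connected derived group. So $\kappa$ is nontrivial on $N$.

Over the maximal unramified extension, the integral points of the
connected N\'eron model of $T_1$ map onto those of $D$. The kernel has
component group $N$. By Lang's theorem, the image of the connecting map
$\partial:D(\cO)\to H^1(F,T)$ is the image of $N$. Also, $G_1(\cO)$ maps onto
$D(\cO)$. So some $z\in G_1(\cO)$ has $\langle\partial z,\kappa\rangle\ne1$.
Conjugation by $z$ preserves $e_G$ and the Leray measure, and translates
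$\inv$ by $\pm\partial z$. The integral therefore vanishes.
\end{proof}

\section{The Fourier transform}\label{sec:fourier}

\subsection{Weil indices}\label{sec:weil}

Let $A=k[t,t^{-1}]$ and $K=k(t)$. For a closed point $w$ of $\mathbb P^1$,
write $F_w$ for the completion and $\Gamma_w$ for its Galois group, so that
$F_0=F$. Integration over $F_w$ is defined by viewing its residue field
as a $k$-vector space. Theorem~\ref{thm:fl} holds over $F_w$, by applying
it to Weil restrictions.

Since $k$ has characteristic zero, $\Gamma_0$ and $\Gamma_\infty$ both map
isomorphically to the fundamental group of $\op{Spec}A$. So $G$, $H$, $\nu$
and the Kostant sections extend over $A$. We choose the volume forms to
be generators over $A$. This changes orbital integrals only by constant
powers of $\LL$.

Fix a positive definite form on $X_*\otimes\mathbb Q$ that is invariant
under $W\rtimes\Theta$. It extends to invariant forms $B$ on $\fg$, on $\fh$,
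and on their inner forms. Put $Q(X)=B(X,X)/2$. This function descends to
$\fc$ and $\fc_H$, compatibly with $\nu$.

For $w=0,\infty$, put $\psi_w(x)=\psi(\op{Res}_wx\,dt/t)$. Since $-1$ is a
square, the Gauss sum $\sum_x\psi(x^2)$ has square $\LL$. We use it as
$\LL^{1/2}$ to define self-dual measures. The Weil index $\gamma_w$ of a
quadratic space is the integral of $\psi_w(Q)$ over any large lattice.
Diagonalizing shows that $\gamma_w$ is a homomorphism from the Witt group
to $\{\pm1\}$. For $u\in k^\times$, it is $1$ on $\langle ut\rangle$, and on
$\langle u\rangle$ it is the quadratic character of $u$. By Milnor's exact
sequence, a unimodular form over $A$ is Witt equivalent over $K$ to a sum
of such forms. Therefore
\begin{equation}\label{eqn:recip}
\gamma_0=\gamma_\infty\quad\text{on unimodular forms over }A.
\end{equation}
On each pure form we put
\[
\cF f(Y)=\gamma_w(B)\int f(X)\,\psi_w(B(X,Y))\,dX,
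\]
with the self-dual measure. By (S4), we have $\cF^2f(X)=f(-X)$.

\subsection{Functions at infinity}

Let $V\subset\fc_H(F_\infty)$ be a cylinder on which $\nu$ is injective, and
whose points are $G$-regular with anisotropic tori. A {\it pure pair}
over $V$, with {\it profile} $\phi:V\to R$, is a pair of test families $h$
for $G$ and $h^H$ for $H$ over $F_\infty$ with the following properties.
They are carried by the preimages of $\nu(V)$ and $V$, and
\[
O_\xi(\nu(a_H),h)=\langle\xi,\kappa\rangle^{-1}\phi(a_H),\qquad
O_\xi(a_H,h^H)=\phi(a_H)
\]
for all $a_H\in V$ and all $\xi$.

\begin{lem}\label{lem:chirp}
Let $y\in\fc_H(F_\infty)$ be $G$-regular with anisotropic torus $T$. There
are arbitrarily small neighborhoods $V$ of $y$ with a pure pair $(h,h^H)$
over $V$ such that $\phi(y)$ is a unit and $(\cF h,\cF h^H)$ is again a
pure pair, over some other cylinder.
\end{lem}

\begin{proof}
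Let $V$ be the image of a small ball $V'\subset\op{Lie}T(F_\infty)$. For each
$\xi$, push the indicator function of $C\times V'$ forward along
$G_\eta\times\op{Lie}T\to\fg_\eta$, where $C$ is a congruence subgroup and $T$
is embedded according to $\xi$. Over $\nu(V)$, the result has constant unit
orbital integral on the class $\xi$. It vanishes on the other classes.
Linear combinations of these functions, and of their analogues for $H$,
give a pure pair $(h_1,h_1^H)$ with profile $1$.

Let $\lambda=t^{2m}$ with $m$ large, and multiply both families by
$\psi_\infty(\lambda Q)$. This gives a pure pair $(h,h^H)$ with profile
$\psi_\infty(\lambda Q)$. Let $L$ be a lattice under which $h_1$ is invariant.
The integral of $\psi_\infty(\lambda Q)$ over $L$ is
$\gamma_\infty(B)|\lambda|^{-\dim\fg/2}$, and over every other coset of $L$ it
is zero. Completing the square gives
\[
\cF h(X)=|\lambda|^{-\dim\fg/2}\,\psi_\infty(-Q(X)/\lambda)\,h_1(-X/\lambda).
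\]
The Leray form is homogeneous of degree $(\dim\fg-r)/2$, where $r$ is the
rank. Also, $-\lambda$ is a square, and scaling by a square preserves the
Kostant section up to rational conjugacy. Hence
\[
O_\xi(a,\cF h)=|\lambda|^{-r/2}\,\psi_\infty(-Q(a)/\lambda)\,
O_\xi\bigl((-\lambda)^{-1}\cdot a,\,h_1\bigr).
\]
The same formula holds for $H$, which has the same rank. So the
transformed pair is pure over $(-\lambda)\cdot V$.
\end{proof}

\subsection{The trace formula}

Let $f_0$ and $f_\infty$ be test families over $F_0$ and $F_\infty$. Call
$f_\infty$ {\it anisotropic} if it is carried by cylinders of regular
semisimple elements with anisotropic centralizers. For $w=0,\infty$, choose
small congruence subgroups $C_w\subset G_\eta(F_w)$, one for each $\eta$,
that fix $f_w$.

Consider $G$-torsors $E$ on $\op{Spec}A$, equipped at $w=0,\infty$ with an
isomorphism to one of the chosen torsors $\eta$, given modulo $C_w$. They
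are the $k$-points of a finite union of stacks of torsors under smooth
affine group schemes on $\mathbb P^1$. These stacks are algebraic and
locally of finite type \cite{He}. Put
\[
\theta(E)=\vol(C_0)\vol(C_\infty)\sum_{X\in\fg_E(A)}f_0(X)f_\infty(X).
\]
The sum runs over a finite dimensional space of sections with bounded
poles.

Suppose that $f_\infty$ is anisotropic. Then the contributing $E$ lie in a
substack of finite type, by the usual reduction theory. Indeed, on a
fixed Galois cover $t=s^m$ with enlarged constants, $E$ gives a bundle
under the split group, and this construction is a morphism of finite
type. The Galois conjugates of that bundle differ from it by bounded
modifications at $0$ and $\infty$. Its degree is bounded, since $G$ has no
split quotient torus if any term occurs. Suppose that a simple root is
large on its Harder--Narasimhan cocharacter. Then the corresponding
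maximal parabolic reduction is unchanged by bounded modifications, so it
descends to $K$. Its Lie algebra contains every $X$ with bounded poles,
and no such $X$ has anisotropic centralizer. So the instability is
bounded too.

We may therefore form the groupoid sum
$I_G(f_0,f_\infty)=\sum_E\theta(E)$. By (S2), it equals $\sum_aI_G(a)$, where
$I_G(a)$ is the contribution of the pairs $(E,X)$ with $\chi(X)=a$. Here $a$
runs over a finite dimensional subspace of $\fc(A)$.

\begin{lem}\label{lem:poisson}
If $f_\infty$ and $\cF f_\infty$ are anisotropic, then
$I_G(f_0,f_\infty)=I_G(\cF f_0,\cF f_\infty)$.
\end{lem}

\begin{proof}
By Serre duality, $\fg_E(A)$ is its own annihilator in
$\fg_E(F_0)\oplus\fg_E(F_\infty)$. Poisson summation for this subspace is a
statement about finite dimensional $k$-vector spaces, and follows from
(S2) and (S4), as in \cite{HK,CLL}. The two Weil indices cancel by
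\eqref{eqn:recip}. So $\theta(E)$ is unchanged for every $E$.
\end{proof}

The next lemma is the product formula of \cite{Ng2}, with arbitrary test
functions at two places.

\begin{lem}\label{lem:product}
Let $a\in\fc(A)$ be generically regular semisimple, with $T=T_a$
anisotropic over $K$. Let $S$ consist of $0$, $\infty$, and the zeros of the
discriminant of $a$. Put $f_w=e_G$ for $w\ne0,\infty$. Then
\[
I_G(a)=\tau\sum_{\kappa'\in\hat T^{\Gamma_K}}\ \prod_{w\in S}O^{\kappa'}(a,f_w)
\]
for a unit $\tau$. If $a=\nu(a_H)$, then the corresponding formula for
$I_H(a_H)$ holds with the same $S$ and $\tau$.
\end{lem}

\begin{proof}
Put $U=\mathbb P^1\setminus S$, and put $C_w=G(\cO_w)$ for $w\ne0,\infty$. The
Kostant section identifies pairs $(E,X)$ over $U$ that have
characteristic $a$ with $T$-torsors. Fix local invariants
$\xi=(\xi_w)_{w\in S}$, with representatives $X_w\in\fg_{\eta_w}(F_w)$. By
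gluing, a pair $(E,X)$ with these invariants is given by a $T$-torsor on
$U$, identifications of it with the $\xi_w$, and cosets $g_wC_w$ in
$G_{\eta_w}(F_w)$, all modulo $\prod_wT(F_w)$. Its weight is
$\prod_w\vol(C_w)f_w(g_w^{-1}X_w)$.

By Lemma~\ref{lem:int}, there are right $C_w$-invariant test functions
$\beta_w$ with
\[
\int_{T(F_w)}\beta_w(xg)\,dt^G(x)=f_w(g^{-1}X_w).
\]
Then $\int\beta_w=O_{\xi_w}(a,f_w)$. Choose congruence subgroups
$U_w\subset T(F_w)$ small enough to fix all the cosets that carry $\beta_w$.
Let $\cP_\xi$ classify $T$-torsors on $U$ with identifications with the
$\xi_w$ modulo $U_w$. Gluing defines a functor from the product of
$\cP_\xi(k)$ and these sets of cosets to the pairs $(E,X)$. The sum of
$\prod\beta_w$ over a fiber is $\prod f_w(X)/\vol(U_w)$. So the contribution
of $\xi$ to $I_G(a)$ is
\[
\#\cP_\xi(k)\prod_{w\in S}\vol(U_w)\,O_{\xi_w}(a,f_w).
\]

The space $\cP_\xi$ is a torsor under the smooth commutative group $\cP_0$.
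The geometric component group of $\cP_0$ is the group of coinvariants of
$X_*(T)$ under the geometric Galois group \cite[\S6]{Ng1}. Since $T$ is
anisotropic, only finitely many components are defined over $k$. The
torsor $\cP_\xi$ is induced from the local torsors $\xi_w$. By Lang's
theorem, it has a $k$-point exactly when the images of the $\xi_w$ under
\eqref{eqn:kottwitz} have sum zero in the finite group
$X_*(T)_{\Gamma_K}$. Detecting this condition by characters gives the
formula, with
\[
\tau=\frac{\#\cP_0(k)}{\op{card}\hat T^{\Gamma_K}}\prod_{w\in S}\vol(U_w).
\]
We may use the same groups $U_w$ for $H$. The ratio $dt^H/dt^G$ lies in
$K^\times$ and is a unit outside $S$. By the product formula for $K$, the two
values of $\tau$ agree.
\end{proof}

\subsection{Stabilization}

\begin{lem}\label{lem:stab}
Let $(h,h^H)$ be a pure pair over $V$ with profile $\phi$. For any test
families $f$ and $f^H$ over $F_0$,
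\[
I_G(f,h)-I_H(f^H,h^H)=\sum_{a_H\in\fc_H(A)\cap V}u(a_H)\,\phi(a_H)
\bigl(O^\kappa(a_H,f)-SO(a_H,f^H)\bigr),
\]
where each $u(a_H)$ is a unit.
\end{lem}

\begin{proof}
Only points $a\in\fc(A)\cap\nu(V)$ contribute to $I_G$. Let $y\in V$ lie over
such a point, and choose $x\in\ft(\bar K)$ over $y$, where
$\bar K\subset\bar F_\infty$. This defines $\rho_a:\Gamma_K\to W\rtimes\Theta$.
The torus $T=T_a$ is anisotropic at $\infty$, so $\hat T^{\Gamma_\infty}$ is the
dual of $H^1(F_\infty,T)$. By purity, only $\kappa'=\kappa$ can contribute in
Lemma~\ref{lem:product}.

Suppose that it does. Then $\rho_a$ fixes $\kappa$, and induces
$\rho':\Gamma_K\to(W\rtimes\Theta)_\kappa/W_H$. By Lemma~\ref{lem:vanish},
$\rho'$ is unramified on $\op{Spec}A$. It agrees with $\rho$ on $\Gamma_\infty$,
because $x$ lies over $y$. Hence $\rho'=\rho$. This says that $y\in\fc_H(K)$.
Since $\nu$ is finite, $y\in\fc_H(A)$.

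So both $I_G$ and $I_H$ are sums over $a_H\in\fc_H(A)\cap V$. For $H$, only
$\kappa'=1$ contributes. The two local factors at $\infty$ are both
$\op{card}H^1(F_\infty,T)\,\phi(a_H)$. At $w\ne0,\infty$ they agree by
Theorem~\ref{thm:fl}. They are units there, because $SO(a_H,e_H)$ is a unit
times the volume of a cylinder that contains the Kostant point. This
proves the identity term by term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fourier} when $H$ has anisotropic
center]
Suppose that $f$ matches $f^H$. Let $b\in\fc_H(A)$ be $G$-regular with
anisotropic torus at $\infty$. The orbital integrals of $\cF^{-1}f$ and
$\cF^{-1}f^H$ are carried by a bounded subset of $\fc_H(F_0)$. The set
$\fc_H(A)$ is discrete in $\fc_H(F_0)\times\fc_H(F_\infty)$. So for a small
neighborhood $V$ of $b$, no other point of $\fc_H(A)\cap V$ lies in that
bounded set. Choose $(h,h^H)$ as in Lemma~\ref{lem:chirp}. By
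Lemma~\ref{lem:poisson},
\[
I_G(\cF^{-1}f,h)-I_H(\cF^{-1}f^H,h^H)=I_G(f,\cF h)-I_H(f^H,\cF h^H).
\]
Apply Lemma~\ref{lem:stab} to both sides. The right side is zero. The left
side is a unit times $O^\kappa(b,\cF^{-1}f)-SO(b,\cF^{-1}f^H)$.

It remains to see that such points $b$ are dense in $\fc_H(F_0)$. The group
$H$ has an anisotropic maximal torus over $F_\infty$. This is true over
$p$-adic fields \cite[Theorem~6.21]{PR} and is a first-order statement, so
it holds by the Ax--Kochen--Ershov theorem. Let $y\in\fc_H(F_\infty)$ be a
$G$-regular point with that torus. Given $b^0\in\fc_H(A)$ and $M$, there
are points $b_n\in b^0+t^Mk[t]^r$ whose coordinates at $\infty$ differ from
those of $t^n\cdot y$ by a bounded amount. Then $t^{-n}\cdot b_n$ tends to
$y$, so $b_n$ has the required properties for large $n$. Since $A$ is dense
in $F_0$, this proves density.

By local constancy, $\cF^{-1}$ preserves matching. So does $\cF=\cF^{-3}$.
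\end{proof}

\subsection{Split central tori}

\begin{proof}[Proof of Theorem~\ref{thm:fourier} in general]
Let $Z$ be the maximal split central torus of $H$. After conjugating the
datum by $W$, we may assume that a generic cocharacter of $Z$ is dominant.
It defines a rational parabolic subgroup $P=MN$ of $G$. Then $H$ is
endoscopic for $M$, and $Z$ is central in $M$.

Each $M$-torsor gives a parabolic subgroup of a pure form of $G$. We drop
the twist from the notation. Since $(G/P)(F)$ is a cylinder, there is a
cylinder $C$ with $CP(F)=G(F)$. Let $\beta(g)=1_C(g)/\int_P1_C(gp)\,dp$, for
a left invariant form $dp$. Put
\[
f_P(X)=\int_{G}\beta(g)\int_{\fn}f\bigl(g(X+Y)\bigr)\,dY\,dg,\qquad X\in\fm(F).
\]
The usual unfolding shows that $f$ and $f_P$ have the same orbital
integrals at $G$-regular $X$, once $dY$ is normalized. Here the Jacobian of
$N\to X+\fn$ cancels that of $\fc_M\to\fc$. The invariants also agree.
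Indeed, a $G$-regular point of the Kostant section of $\fm$ is rationally
conjugate to its sum with the remaining simple root vectors, and that sum
is rationally conjugate to a point of the Kostant section of $\fg$.
Finally, $(\cF f)_P=\cF(f_P)$, since the orthogonal complement of $\fm$ is
hyperbolic. So we may replace $G$ by $M$.

Now $Z$ is central in $G$, and $X_*(Z)$ embeds in the torsion-free quotient
of $\pi_1(G)_\Gamma$. Multiply $\kappa$ by a finite order character of that
quotient, so that it becomes trivial on $X_*(Z)$. This changes neither $H$
nor the pairings $\langle\xi,\kappa\rangle$. It makes $H/Z$ an endoscopic
group of $G/Z$, with anisotropic center. Split off $\op{Lie}Z$ orthogonally
from $\fg$ and $\fh$. For each $z\in\op{Lie}Z(F)$, the functions $f(z+\cdot)$
and $f^H(z+\cdot)$ match. By the case already proved, so do their Fourier
transforms. Taking the Fourier transform in $z$ completes the proof.
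\end{proof}

\section{Endoscopic matching of test functions}

We first show that every test family has a match in the sense of
Section~\ref{sec:matching}. We argue by induction on
$d=\dim\fg_{\rm der}$. If $d=0$, then $H=G$ and we take
$f^H=\sum_\eta\langle\eta,\kappa\rangle f_\eta$. Assume that $d>0$. Write $\fz$
for the center of $\fg$, and $\cN$ for the nilpotent cone of any pure form.

\subsection{Descent}

\begin{lem}\label{lem:descent}
A test family that vanishes on $\fz+\cN$ has a match.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:int}, the function $O^\kappa(\cdot,f)$ is carried by a
cylinder $\Omega\subset\fc_H(F)$ that has no point over $\chi(\fz)$.

Take a point $a_H\in\Omega$, possibly singular, and a lift $x\in\ft(\bar F)$.
Let $M$ and $M_H$ be the centralizers of the semisimple parts of the
Kostant points over $\nu(a_H)$ and $a_H$. They are quasi-split, because
their Lie algebras contain regular nilpotent elements. Their roots are
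the roots of $G$ and $H$ that vanish at $x$, and $M\ne G$. The Galois action
on $x$ makes $M_H$ an endoscopic group of $M$, with the same $\kappa$. Let
$\heartsuit$ denote the locus where no root of $G$ outside $M$ vanishes.
The maps $\fc_M^\heartsuit\to\fc$ and $\fc_{M_H}^\heartsuit\to\fc_H$ are \'etale,
$a_H$ lifts to $\fc_{M_H}^\heartsuit(F)$, and
\begin{equation}\label{eqn:slice}
G\times^M\fm^\heartsuit\simeq\fg\times_\fc\fc_M^\heartsuit.
\end{equation}
Only finitely many root subsystems and Galois actions occur. By
Lemma~\ref{lem:int}(1), $\Omega$ is covered by the images of finitely many
cylinders $B_i$, each in one of the spaces $\fc_{M_H}^\heartsuit(F)$.

Fix $i$, and pull $f$ back to the twists of \eqref{eqn:slice}, over a
cylinder of $\fc_M^\heartsuit(F)$ that contains the image of $B_i$. The
$F$-points of the twist by $\eta$ are covered by the spaces
$G_\eta\times\fm_\zeta^\heartsuit$, where $\zeta$ runs over the $M$-torsors that
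induce $\eta$. Lift $f$ to these spaces by Lemma~\ref{lem:int}(3), and
integrate over $G_\eta$. This gives a test family $f_M$. Orbit by orbit, its
integrals are those of $f$, up to the absolute value of an invertible
function on $\fc_M^\heartsuit$.

We compare the invariants. The Kostant sections of $M$ and $G$ both give
regular elements of $\fg$ over all of $\fc_M^\heartsuit$. They differ by a
torsor $\delta$ under the regular centralizer $J_M$, and
$\inv_G=\inv_M+\delta$. Pull $\delta$ back to $\fc_{M_H}^\heartsuit$. Push it along
the homomorphism $J_M\to J_{M_H}$ of \cite[\S2.5]{Ng2}, and then into $M_H$ by
the Kostant section. We get an $M_H$-torsor on all of
$\fc_{M_H}^\heartsuit$. Its isomorphism class divides $B_i$ into finitely many
cylinders. Since $\kappa$ is central in $\hat M_H$, the functoriality of
\eqref{eqn:kottwitz} shows that $\langle\delta,\kappa\rangle$ is constant on the
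$G$-regular points of each of them.

Thus $O^\kappa(\cdot,f)=\epsilon\,O^\kappa(\cdot,f_M)$ on the $G$-regular points
of $B_i$, for a test function $\epsilon$ on $B_i$. By induction $f_M$ has a
match. So on $B_i$, the function $O^\kappa(\cdot,f)$ is the stable orbital
integral of a test function $f_i$ on $\fm_H(F)$, carried over $B_i$.

Let $n(a_H)$ be the number of points of $\bigsqcup B_i$ over $a_H$. Then
$1_\Omega/n$ is a test function. Multiply $f_i$ by it, and by the absolute
Jacobian of $\fc_{M_H}^\heartsuit\to\fc_H$. Tensor with a test function of
integral one on $H(F)$, and push forward along the smooth map
$H\times\fm_H^\heartsuit\to\fh$. Let $f^H$ be the sum of the results. A stable
orbital integral is the density of a measure pushed to the Chevalley
quotient. So each of the $n(a_H)$ points over $a_H\in\Omega$ contributes
$O^\kappa(a_H,f)/n(a_H)$ to $SO(a_H,f^H)$. Outside $\Omega$, both sides vanish.
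\end{proof}

\subsection{The nilpotent cone}

Call two test functions {\it equivalent} if all their regular semisimple
orbital integrals agree. Define a dilation by
\[
Df(z+X)=f(z+t^2X),\qquad z\in\fz,\quad X\in\fg_{\rm der}.
\]
It preserves equivalence. In this subsection we work on one pure form,
which we write as $\fg$.

Let $\cN_j$ be the union of the nilpotent orbits of dimension at most $j$.
Then $\cN_{d-1}=\cN$. The $F$-points of $\cN_j\setminus\cN_{j-1}$ form finitely
many rational orbits $o_i$. Each is stable under scaling by squares, and
its Liouville form is homogeneous of degree $j/2$. Suppose that $f$
vanishes on $\fz+\cN_{j-1}$. By Lemma~\ref{lem:int}(4), its integral
$\mu_i(f)$ over $z+o_i$ is a test function of $z$, and
\begin{equation}\label{eqn:homog}
\mu_i(Df)=\LL^j\mu_i(f).
\end{equation}

\begin{lem}\label{lem:cone}
If $f$ vanishes on $\fz+\cN_{j-1}$ and all $\mu_i(f)$ are zero, then $f$ is
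equivalent to a function that vanishes on $\fz+\cN_j$.
\end{lem}

\begin{proof}
Fix $i$ and $N\in o_i$. The centralizer $G_N$ is unimodular. By
Lemma~\ref{lem:int}(3), there is a test function $\alpha$ on $\fz\times G$ with
\[
f(z+gN)=\int_{G_N}\alpha(z,gx)\,dx.
\]
Our hypothesis gives $\int_G\alpha(z,g)\,dg=0$. Choose a congruence subgroup
$C$ under which $\alpha$ is right invariant. Let $\phi$ be the indicator
function of $C\cdot N+L$, where $L\subset\fg_{\rm der}(F)$ is a $C$-stable
lattice. If $L$ is small, this set meets $\cN_j(F)$ only in $C\cdot N$. Put
\[
u_i(z+X)=\frac{\vol(C\cap G_N)}{\vol(C)}\int_G\alpha(z,g)\,\phi(g^{-1}X)\,dg.
\]
This function equals $f$ on $\fz+o_i$ and vanishes on the rest of
$\fz+\cN_j$. By Fubini's theorem, its orbital integrals are multiples of
$\int_G\alpha(z,g)\,dg$, so they vanish. The required function is
$f-\sum_iu_i$.
\end{proof}

\subsection{A B\'ezout identity}\label{sec:bezout}

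\begin{proof}[Proof of Theorem~\ref{thm:match} for pure inner forms]
Put
\[
P(x)=\prod_{j=0}^{d-1}(x-\LL^j).
\]
Apply \eqref{eqn:homog} and Lemma~\ref{lem:cone} for $j=0,\ldots,d-1$ in
turn. For every test family $f$, we find that $P(D)f$ is equivalent to a
family that vanishes on $\fz+\cN$. By Lemma~\ref{lem:descent}, it has a
match.

A change of variables gives $\cF D=\LL^{2d}D^{-1}\cF$. Hence
\[
P(\LL^{2d}D^{-1})f=\cF\bigl(P(D)\cF^{-1}f\bigr),
\]
and this has a match by Theorem~\ref{thm:fourier}. The roots of $P(x)$ are
the $\LL^j$, and those of $P(\LL^{2d}x^{-1})$ are the $\LL^{2d-j}$, for
$0\le j<d$. The exponents in the first list are less than $d$, and those
in the second are greater than $d$. So the difference of a root from each
list is a unit of $R$. Therefore there are $U,V\in R[x,x^{-1}]$ with
\[
P(x)U(x)+P(\LL^{2d}x^{-1})V(x)=1.
\]
Then
\[
f=P(D)\bigl(U(D)f\bigr)+P(\LL^{2d}D^{-1})\bigl(V(D)f\bigr)
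\]
is a sum of two families that have matches. This completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:germs}]
For each orbit $o_i$, fix one function $\phi$ as in the proof of
Lemma~\ref{lem:cone}, and divide it by its integral over $o_i$. Let $\phi_i$
be its product with the indicator function of a lattice in $\fz$. Near
$z=0$, a test function does not depend on $z$. Subtract multiples of the
$\phi_i$ and apply Lemma~\ref{lem:cone}, in order of increasing dimension.
We reach a function that vanishes on $\cN$, whose orbital integrals vanish
near $0$ by Lemma~\ref{lem:int}(4). This proves the first assertion. For
the second, apply the first to a match of $\phi_i$.
\end{proof}

\subsection{Arbitrary inner forms}\label{sec:inner}

A general inner form $G'$ is given by a torsor under $G_{\rm ad}$, and its
transfer factor is defined only relative to a base point. Following
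\cite{LS}, consider
\[
G_2=Z(G)^0\times\bigl((G_{\rm sc}\times G_{\rm sc})/Z(G_{\rm sc})\bigr),
\]
with the center embedded diagonally. The diagonal map $G_{\rm ad}\to G_2$
makes $\fg'\oplus\fg'_{\rm der}$ a pure inner form of $\op{Lie}G_2$.

A cocharacter of the second factor of $G_2$ is a pair of coweights
$(x,y)$ with $x-y$ in the coroot lattice. Put $\kappa_2(x,y)=\kappa(x-y)$,
and let $\kappa_2$ be trivial on the first factor. This character is fixed
by $W_H\times W_H$ and by the diagonal action of $\rho$. It defines an
endoscopic group with Lie algebra $\fh\oplus\fh_1$, where $\fh=\fz\oplus\fh_1$.

Fix a regular semisimple $\bar X\in\fg'_{\rm der}(F)$, and a point $\bar a_H$
in the Chevalley quotient of $\fh_1$ lying over $\chi(\bar X)$. If there is no
such pair, the right side in Theorem~\ref{thm:match} is zero and we take
$f^H=0$. Otherwise the relative transfer factor, in Kostant's
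normalization, is
\[
\Delta(a_H,X)=\langle\inv(X,\bar X),\kappa_2\rangle,
\]
computed at the point $(a_H,\bar a_H)$.

\begin{proof}[Proof of Theorem~\ref{thm:match} in general]
Choose a test function $\bar f$ with integral $1$ on the orbit of $\bar X$
and integral $0$ on the other orbits over $\chi(\bar X)$. By the case of
pure inner forms, $f\otimes\bar f$ has a match $f_2$ on $\fh\oplus\fh_1$.
Integrate $f_2$ in its second variable over the fiber at $\bar a_H$. The
result is a test function $f^H$ with the required property.
\end{proof}

\section{Open problems}

\subsection{Cutting and pasting}

Isogenous abelian varieties have the same count in every summation
theory, by (S2) and Lang's theorem. This suggests that
Theorem~\ref{thm:fl} holds without the hypothesis that the theory is
motivic. If so, our proofs would show that endoscopic matching follows
from the rules (S1)--(S4) alone.

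\subsection{Denominators}

The proof of Theorem~\ref{thm:fourier} cancels the class of a generalized
Prym variety and certain stable orbital integrals. Do our theorems remain
true when only $\LL$ and the $\LL^i-1$ are inverted?

\subsection{Groups and twisted endoscopy}

Over $p$-adic fields,matching on groups reduces to matching on Lie algebras by descent, and
twisted matching reduces to the standard and nonstandard cases. We expect
these reductions to work in any summation theory, for endoscopic data of
finite order. We have not carried them out.

\end{document}
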